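\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\seq}{\subseteq}
\newcommand{\stm}{\setminus}
\newcommand{\est}{\varnothing}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\title[Families intersecting in a translate]
  {Families intersecting in a translate \\ in finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 05D05; Secondary: 11B75}

\begin{document}
\baselineskip 16pt

\begin{abstract}
Chung, Frankl, Graham, and Shearer conjectured in 1986 that if any two
members of a family of subsets of $\Z/n\Z$ have in common a translate of a
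fixed set $B$, then the family has at most $2^{n-|B|}$ members. We prove this
bound up to an absolute constant factor for all $n$ and $B$. We prove it
exactly, and find the extremal families, whenever distinct translates of $B$
differ in more than an absolute constant number of elements.

Both results are valid in every finite group. For words over an alphabet
larger than an absolute constant we obtain the conjectured bound with no
restriction on $B$. In the binary case, the exact bound is left open for sets
which nearly coincide with another of their translates.
\end{abstract}

\maketitle

\section{The problem and its background}

Given a subset $B$ of a finite group $G$, we call a family $\cF$ of subsets
of $G$ \emph{$B$-intersecting} if for any $x,y\in\cF$ there is $t\in G$ with
  $$ tB\seq x\cap y. $$
The obvious examples are the \emph{kernel systems}
$\cK_t:=\{x\seq G\colon tB\seq x\}$. Chung, Frankl, Graham, and
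Shearer~\cite{cfgs} conjectured that for $G$ cyclic nothing is larger; that
is, that every $B$-intersecting family satisfies
\begin{equation}\label{e:conj}
  |\cF|\le 2^{|G|-|B|}.
\end{equation}
The problem appears as Conjecture~4.1 in the survey of Ellis~\cite{e}. Its
authors settled the first natural case.

\begin{theorem}[\cite{cfgs}]
If $G=\Z/n\Z$ and $B$ is a block of consecutive residues, then every
$B$-intersecting family satisfies \eqref{e:conj}.
\end{theorem}

Another proof was given by Russell~\cite{r}. Griggs and Walker~\cite{gw}
proved the analogue of \eqref{e:conj} for ordinary translates in an interval
of integers, and showed that for a fixed set of integers $B$ the conjecture
is true for infinitely many moduli. F\"uredi, Griggs, Holzman, and
Kleitman~\cite{fghk} proved it for $|B|=3$.

There is also a weighted form of the question. For $0<p\le1/2$, let $\mu_p$
be the distribution of a random subset of a finite set, containing each
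element independently with probability $p$. One asks whether
\begin{equation}\label{e:biased}
  \mu_p(\cF)\le p^{|B|},
\end{equation}
which is \eqref{e:conj} for $p=1/2$. If $p\le1/(|B|+1)$, then
\eqref{e:biased} follows just from the fact that any two members of $\cF$
share $|B|$ elements; see \cite{ak,f}. This range shrinks as $B$ grows, and
outside it the size of the intersections alone is not enough. For $p=1/2$ and
arbitrary $B$, we do not know of an earlier estimate that comes within a
bounded factor of \eqref{e:conj}.

\section{The main result}

For $B\seq G$ and $t\in G$ we write $\Delta_B(t):=|tB\stm B|$. If $B$ is
non-empty and proper, then $\delta(B)$ denotes the smallest positive value of
$\Delta_B$.

\begin{theorem}\label{t:main}
For a suitable absolute constant $C$ the following holds. Let $B$ be a
non-empty, proper subset of a finite group $G$, let $0<p\le1/2$, and let
$\cF$ be a $B$-intersecting family. Then
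\begin{itemize}
\item[(i)] $\mu_p(\cF)\le Cp^{|B|}$;
\item[(ii)] if $p^{\delta(B)}\le1/C$, then $\mu_p(\cF)\le p^{|B|}$, with
  equality only for the kernel systems.
\end{itemize}
\end{theorem}

Thus \eqref{e:biased} is true for all $G$ and $B$ in the range $p\le1/C$,
which does not depend on $B$, and \eqref{e:conj} is true whenever
$\delta(B)\ge\log_2C$.

This falls short of the whole conjecture. For $G=\Z/n\Z$, each set for which
we get \eqref{e:conj} only up to the factor $C$ is a union of cosets of a
non-zero subgroup $\langle t\rangle$ and of fewer than $\log_2C$ arithmetic
progressions with difference $t$. All very small sets are of this kind. Such
a set is determined by $t$, by the ends of the progressions, and by one bit
for each coset, so that at most $n^{O(1)}2^{n/2}$ of the $2^n$ subsets are
exceptional. The constant $C$ is effective, but large.

Each element of $G$ lies in at most $|B|$ translates of $B$, but this by
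itself does not imply even (i). To see this, let $m\ge3$ and $\binom m2\le k$,
and adjoin a fixed set of size $k-m+2$ to each $(m-2)$-subset of a disjoint
$m$-set. We get at most $k$ sets of size $k$. Any two sets containing the
fixed set and at least $m-1$ of the other $m$ elements have one of them in
common, and these sets form a family of $\mu_{1/2}$-measure $(m+1)2^{-k}/4$.
We exclude such configurations by describing the sets $B$ for which
$\Delta_B$ has many small values.

The auxiliary results are gathered in Section~\ref{s:tools}, and
Theorem~\ref{t:main} is proved in Section~\ref{s:proof}. In
Section~\ref{s:words} we apply it to words over larger alphabets. We
abbreviate $\mu_p$ as $\mu$, the ground set being clear from the context.
Everywhere $p\le1/2$, and the constants implied by $\ll$ are absolute.

\section{The tools}\label{s:tools}

We have $|tB\stm sB|=\Delta_B(s^{-1}t)$, and consequently
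  $$ \Delta_B(t^{-1})=\Delta_B(t),\qquad
     \Delta_B(st)\le\Delta_B(s)+\Delta_B(t). $$
The first lemma is obtained by playing this subadditivity, together with the
growth of product sets, against an averaging bound. The technique goes back
to Erd\H os and Heilbronn~\cite{eh} and Olson~\cite{o}. It is used in this
form by Lev~\cite{l} for groups of prime order, and related estimates for
abelian groups can be found in \cite{dgms}.

\begin{lemma}\label{l:periods}
Let $B\seq G$, let $L\ge1$, and put $P:=\{t\in G\colon\Delta_B(t)\le L\}$. If
$|P|>24L$, then there is a set $K\seq G$ such that $tK=K$ for all $t\in P$,
and $D:=B\triangle K$ has at most $2L$ elements. Moreover,
$\Delta_B(t)=\Delta_D(t)$ for all $t\in P$.
\end{lemma}

\begin{proof}
The set $P$ is symmetric and contains the identity. Let $H$ be the subgroup
it generates. For $i\ge1$ we have
\begin{equation}\label{e:growth}
  |P^{3i-2}|\ge\min\{|H|,\,i|P|\}.
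\end{equation}
Indeed, if $P^{3i-2}\ne H$, then there are elements $g_0,\dotsc,g_{i-1}$ of
word lengths $0,3,\dotsc,3i-3$ with respect to $P$, and the sets $g_jP$ are
disjoint subsets of $P^{3i-2}$.

Let $K$ be the union of those cosets $Hg$ which have more than half of their
elements in $B$. The intersections $E$ of $D$ with the cosets $Hg$ satisfy
$|E|\le|H|/2$. For $t\in H$ we have $tB\triangle B=tD\triangle D$, whence
  $$ \Delta_B(t)=\Delta_D(t)=\sum_E\Delta_E(t). $$
Since $\sum_{t\in H}|tE\cap E|\le|E|^2$, the mean value of $\Delta_E$ on any
non-empty subset of $H$ with at least $2|E|$ elements is at least $|E|/2$.

Suppose that $2|E|>|P|$ for some $E$, and let
$i:=\lceil2|E|/|P|\rceil\le4|E|/|P|$. By \eqref{e:growth} we can average over
$P^{3i-2}$, and subadditivity gives
  $$ |E|/2\le 3iL\le 12L|E|/|P|, $$
contrary to $|P|>24L$. Hence we can average over $P$ itself for every $E$,
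which yields $|D|/2\le L$.
\end{proof}

In the rest of this section we deal with families of subsets of an arbitrary
finite set $V$. We need the Harris inequality.

\begin{lemma}[\cite{h}]\label{l:harris}
With respect to $\mu$, two increasing functions, or two decreasing functions,
have non-negative covariance. An increasing and a decreasing function have
non-positive covariance.
\end{lemma}

The next lemma combines Shearer's inequality~\cite{cfgs} with the entropy
argument of Impagliazzo, Moore, and Russell~\cite{imr}.

\begin{lemma}\label{l:entropy}
Suppose that no element of $V$ belongs to more than $m$ of the sets
$U_i\seq V$. Let $f$ be the indicator function of a family of measure
$\alpha>0$, and let $f_i$ be its conditional expectation given $x\cap U_i$.
If $f_i\le\theta$ for all $i$, then
  $$ \sum_i\Var f_i\le 2m\theta\alpha\ln(1/\alpha). $$
\end{lemma}

\begin{proof}
Write $\Ent g:=\E(g\ln g)-\E g\,\ln\E g$. The second derivative of $z\ln z$
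is at least $1/\theta$ on $(0,\theta]$, so that
$\Var f_i\le2\theta\Ent f_i$.

Let $\nu:=f\mu/\alpha$, order $V$, and let $h_v$ be the expected relative
entropy, with respect to the Bernoulli law with mean $p$, of the $\nu$-law of
the coordinate $v$ given all earlier coordinates. By the chain rule,
$\sum_vh_v=\ln(1/\alpha)$. Now $\alpha^{-1}\Ent f_i$ is the relative entropy
of the marginal of $\nu$ on $U_i$. By the chain rule and convexity, it is at
most $\sum_{v\in U_i}h_v$. It remains to sum over $i$.
\end{proof}

Let $\cH$ be a collection of non-empty subsets of $V$, called \emph{edges}.
Two families are \emph{cross-$\cH$-intersecting} if each member of the first
and each member of the second contain a common edge. A family is
\emph{$\cH$-intersecting} if this holds for two copies of it. Elements $u,v$
are \emph{close} if $u=v$ or some edge through $u$ meets some edge through
$v$, and a non-empty set is \emph{local} if any two of its elements are
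close. We denote by $\hat f(S)$ the coefficients of $f$ in the orthonormal
basis
  $$ \chi_S(x):=\prod_{v\in S}\frac{x_v-p}{\sqrt{p(1-p)}}\qquad(S\seq V), $$
where $x_v$ is the indicator of $v\in x$. The following is an eigenvalue
bound of the kind used by Friedgut~\cite{f} and by Ellis, Filmus, and
Friedgut~\cite{eff}.

\begin{lemma}\label{l:cross}
Suppose that $\sum_{e\in\cH\colon v\in e}p^{|e|}\le d$ for every $v\in V$.
If $f$ and $g$ are the indicator functions of cross-$\cH$-intersecting
families of measures $\alpha$ and $\beta$, then
\begin{equation}\label{e:cross}
  \alpha\beta\le4d^2(1-\alpha)(1-\beta).
\end{equation}
If, in addition, $f=g$, then $\alpha\le2d$ and
\begin{equation}\label{e:local}
  \alpha^2\le2d\sum_{S\ \mathrm{local}}\hat f(S)^2+4d^2\alpha.
\end{equation}
\end{lemma}

\begin{proof}
Choose $J\seq V$ according to $\mu$, conditioned on containing no edge. Given
$J$, choose the pairs $(x_v,y_v)$ independently as follows. For $v\in J$ take
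$(1,1)$ or $(0,0)$, with probabilities $p$ and $1-p$. For $v\notin J$ take
$(1,0)$, $(0,1)$, or $(0,0)$, with probabilities $p$, $p$, and $1-2p$. Then
$x\cap y\seq J$, and therefore
\begin{equation}\label{e:expansion}
  0=\E f(x)g(y)=\alpha\beta+\sum_{S\ne\est}\lambda(S)\hat f(S)\hat g(S),
  \qquad \lambda(S):=\E\prod_{v\in S}\omega_v,
\end{equation}
where $\omega_v=1$ for $v\in J$, and $\omega_v=-p/(1-p)$ otherwise. Note that
$|\omega_v|\le1$.

Let $b_v$ be the indicator of the event that $e\stm\{v\}\seq J$ for some edge
$e\ni v$. Given $J\stm\{v\}$, the element $v$ belongs to $J$ with probability
$p$ if $b_v=0$, and with probability $0$ if $b_v=1$. Thus
  $$ \E(\omega_v\mid J\stm\{v\})=-\frac p{1-p}\,b_v, $$
and $|\lambda(S)|\le2p\,\E b_v$ for any $v\in S$. If $u,v\in S$ are not
close, then $b_v$ does not depend on the coordinate $u$. In this case we can
repeat the step for $u$, getting $|\lambda(S)|\le4p^2\,\E b_ub_v$.

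The functions $b_v$ and $b_ub_v$ are increasing, and $J$ is conditioned on a
decreasing event. By Lemma~\ref{l:harris}, dropping the conditioning does not
decrease their expectations. Without it we have $\E b_v\le d/p$, and
$b_u,b_v$ are independent when $u,v$ are not close. Hence
$|\lambda(S)|\le2d$ for every $S\ne\est$, and $|\lambda(S)|\le4d^2$ if,
moreover, $S$ is not local. All assertions now follow from
\eqref{e:expansion} by the Cauchy--Schwarz inequality and Parseval's
identity.
\end{proof}

Our last lemma shows that when the degrees are small, few edges account for
almost all of an intersecting family. The removal of dense pieces in its
proof is borrowed from the junta method of Keller and Lifshitz~\cite{kl} and
the spread approximations of Kupavskii and Zakharov~\cite{kz}.

\begin{lemma}\label{l:junta}
Suppose that all edges of $\cH$ have size $r\ge1$, and no element lies in
more than $r$ edges. For any $\cH$-intersecting family $\cF$ there are a
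collection $\cH'\seq\cH$ of at most $r^{15}$ edges and an $\cH'$-intersecting
subfamily $\cF'\seq\cF$ with
  $$ \mu(\cF\stm\cF')\ll p^{11r/10}. $$
\end{lemma}

\begin{proof}
Put $\rho:=p^r$. We can assume that $\rho$ is smaller than a suitable
absolute constant, since otherwise $\cF'=\est$ will do. As
$r\le\log_2(1/\rho)$, fixed powers of $r$ are then negligible compared with
fixed positive powers of $1/\rho$. By Lemma~\ref{l:cross}, we have
$\mu(\cF)\le2r\rho$.

For $Y\seq V$, let $N(Y)$ be the union of $Y$ and all edges meeting $Y$, so
that $|N(Y)|\le r^2|Y|$. The set of elements close to $v$ is
$U_v:=N^2(\{v\})$, and each element belongs to at most $r^4$ of the sets
$U_v$. By a \emph{cylinder with base $U_v$} we mean the family of all
$x\seq V$ with a prescribed intersection with $U_v$.

Starting with $\cF$, as long as the current family has relative measure at
least $\rho^{1/8}$ in some cylinder, we remove its part lying in that
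cylinder. Let $\cC_1,\dotsc,\cC_m$ be the cylinders used. Then $\cF$ has
relative measure at least $\rho^{1/8}$ in each of them, and
\begin{equation}\label{e:cyl}
  \sum_{i=1}^m\mu(\cC_i)\le\rho^{-1/8}\mu(\cF)\le2r\rho^{7/8}.
\end{equation}
Let $f$ be the indicator function of the family left at the end, and $\alpha$
its measure. Each local set lies in some $U_v$. Hence, if $\alpha>0$, then
Lemma~\ref{l:entropy} gives
  $$ \sum_{S\ \mathrm{local}}\hat f(S)^2
       \le\sum_v\sum_{\est\ne S\seq U_v}\hat f(S)^2
       \le2r^4\rho^{1/8}\alpha\ln(1/\alpha). $$
By \eqref{e:local} we get $\alpha\le4r^5\rho^{9/8}\ln(1/\alpha)+4r^2\rho^2$,
which forces $\alpha\le\rho^{11/10}$. If $m=0$, we are done.

Consider now any set $Y$ with $|Y|\le2r^{14}$. Call $x\in\cF$
\emph{$Y$-good} if its trace $w:=x\cap N(Y)$ has the following properties:
\begin{itemize}
\item[(a)] the family $\cF_w:=\{z\seq V\stm N(Y)\colon w\cup z\in\cF\}$ has
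  measure at least $\rho^{1/4}$;
\item[(b)] no edge $e$ disjoint from $Y$ satisfies both $e\cap N(Y)\seq w$
  and $|e\cap N(Y)|\ge r/2$.
\end{itemize}
Any two $Y$-good sets contain a common edge meeting $Y$. For if not, and
$w,w'$ are their traces, then by (b) the families $\cF_w$ and $\cF_{w'}$ are
cross-intersecting with respect to those sets $e\stm N(Y)$, $e\in\cH$, which
have more than $r/2$ elements. Then (a) and \eqref{e:cross}, with
$d=r\rho^{1/2}$, give $\rho^{1/2}\le4r^2\rho$, which is false.

Property (b) is independent of $x\cap Y$, and for a $\mu$-random set it fails
with probability at most $r|N(Y)|\rho^{1/2}\le\rho^{1/4}$. Consequently, for
any cylinder $\cC$ whose base is contained in $Y$ we have
\begin{equation}\label{e:bad}
  \mu(\{x\in\cF\cap\cC\colon x\text{ is not $Y$-good}\})
                                                \le2\rho^{1/4}\mu(\cC).
\end{equation}

Let $U$ and $U'$ be the bases of $\cC_1$ and $\cC_i$. We claim that some edge
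meets both. Otherwise, a random member of $\cC_1$ contains an edge meeting
$U'$ with probability at most $r^5\rho$. Since
$\rho^{1/8}>2\rho^{1/4}+r^5\rho$, estimate \eqref{e:bad} shows that some
$(U\cup U')$-good set contains no edge meeting $U'$. In the same way, some
$(U\cup U')$-good set contains no edge meeting $U$. These two sets have no
common edge meeting $U\cup U'$, a contradiction.

If $U=U_v$, it follows that the bases of all the $\cC_i$ lie in
$Y:=N^7(\{v\})$, a set of size at most $r^{14}$. Let $\cH'$ consist of the
edges meeting $Y$, and $\cF'$ of the $Y$-good sets. By \eqref{e:cyl} and
\eqref{e:bad},
  $$ \mu(\cF\stm\cF')\le\alpha+4r\rho^{9/8}\le2\rho^{11/10}, $$
as required.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

We write $k:=|B|$, $\Delta:=\Delta_B$, $\delta:=\delta(B)$, and
$P_L:=\{t\in G\colon\Delta(t)\le L\}$. A positive value $L$ of $\Delta$ is
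called \emph{crowded} if $|P_L|>24L$. For each crowded $L$ we fix sets $K_L$
and $D_L$ as in Lemma~\ref{l:periods}, and split $D_L$ into
$B_L^+:=B\stm K_L$ and $B_L^-:=K_L\stm B$. As $L$ is a value of
$\Delta_{D_L}$, we have
\begin{equation}\label{e:size}
  L\le|B_L^+|+|B_L^-|\le2L,
\end{equation}
and the invariance of $K_L$ gives
\begin{equation}\label{e:shape}
  tB=(K_L\stm tB_L^-)\cup tB_L^+\qquad(t\in P_L).
\end{equation}

Our first aim is to find $s\in G$ with
\begin{equation}\label{e:stable}
  \mu(\cF\stm\cK_s)\ll p^{k+\delta/20};
\end{equation}
clearly, this implies (i). Say that a family has \emph{radius at most $L$} if
it is $\{stB\colon t\in P_L\}$-intersecting for some $s\in G$. Any
$B$-intersecting family has radius at most $k$, and a family of radius at
most $0$ is contained in a kernel system. If a positive integer $L$ is not a
value of $\Delta$, then $P_L=P_{L-1}$. Since
$\sum_{L\ge\delta}p^{L/20}\ll p^{\delta/20}$, estimate \eqref{e:stable} is a
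consequence of the following claim: \emph{if $L$ is a positive value of
$\Delta$ and $\cF$ has radius at most $L$, then the radius can be made at
most $L-1$ by deleting a subfamily of measure $\ll p^{k+L/20}$.}

To prove the claim, we translate $\cF$ so that it is
$\{tB\colon t\in P_L\}$-intersecting. We show first that after a deletion of
the permitted size, it becomes $\{tB\colon t\in X\}$-intersecting for a set
$X$ with $|X|\ll L^{15}$. If $L$ is not crowded, we take $X:=P_L$. Suppose
that $L$ is crowded, omit the subscript in $K_L$ and $B_L^\pm$, and put
$a:=|B^+|$ and $b:=|B^-|$. Then $|K|=k-a+b$. Let $\cF_1$ consist of the
members of $\cF$ which do not contain $K$, and $\cF_2$ of those which do.

Write $T(x):=\{t\in P_L\colon tB\seq x\}$. If $x\in\cF_1$ and $v\in K\stm x$,
then $v\in tB^-$ for every $t\in T(x)$ by \eqref{e:shape}. Hence
$|T(x)|\le b$, and $T(x)\seq tB^-(B^-)^{-1}$ for every $t\in T(x)$. Since the
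sets $T(x)$ pairwise intersect, their union $X_1$ over all $x\in\cF_1$ has at
most $b^3$ elements. Any two members of $\cF$, at least one of which is in
$\cF_1$, contain a common translate $tB$ with $t\in X_1$.

Next, any two of the sets $x\stm K$ with $x\in\cF_2$ contain a common set
$tB^+$ with $t\in P_L$, and no element lies in more than $a$ such sets. If
$a\ge L/2$, we apply Lemma~\ref{l:junta} on $G\stm K$ with $r=a$. It allows
us to delete from $\cF_2$ a subfamily of measure
  $$ \ll p^{|K|+11a/10}\le p^{k+L/20} $$
so that the rest is $\{tB\colon t\in X_2\}$-intersecting, with
$|X_2|\le a^{15}$. If $a<L/2$, then $b>L/2$ by \eqref{e:size}, and we delete
all of $\cF_2$ and let $X_2:=\est$. This is permitted, since by
Lemma~\ref{l:cross} (or trivially, for $a=0$) we have
  $$ \mu(\cF_2)\le\max\{1,2a\}\,p^{|K|+a}\le Lp^{k+L/2}\ll p^{k+L/20}. $$
In both cases $X:=X_1\cup X_2$ is as required.

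Now we delete every set containing two translates $tB$ and $t'B$ with
$t,t'\in X$ and $\Delta(t^{-1}t')\ge L/2$. The measure lost is at most
  $$ |X|^2p^{k+L/2}\ll L^{30}p^{k+L/2}\ll p^{k+L/20}. $$
If anything remains, fix a remaining set $x_0$ and $s\in X$ with
$sB\seq x_0$. For any remaining $x$ and $y$ there are $t,t'\in X$ with
$tB\seq x\cap y$ and $t'B\seq x\cap x_0$, and then
  $$ \Delta(s^{-1}t)\le\Delta(s^{-1}t')+\Delta(t'^{-1}t)<L. $$
This proves the claim, and with it \eqref{e:stable} and (i).

\medskip
We turn to (ii). Assume that $p^\delta$ is sufficiently small and that
$\mu(\cF)\ge p^k$; we must show that $\cF$ is a kernel system. Observe that
for any fixed $c>0$ the sum $\sum_{L\ge\delta}L^2p^{cL}$ tends to $0$ with
$p^\delta$, being at most $p^{c\delta/2}\sum_{L\ge1}L^22^{-cL/2}$.

Translating, we assume that \eqref{e:stable} holds with $s=1$. For $u\seq B$
let
  $$ \cF_u:=\{z\seq G\stm B\colon u\cup z\in\cF\}, $$
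and write $\mu(\cF_B)=1-\eps$. From $\mu(\cF)\ge p^k$ we get
\begin{equation}\label{e:lower}
  \mu(\cF\stm\cK_1)\ge\eps p^k,
\end{equation}
so that $\eps\le1/4$ by \eqref{e:stable}. We shall prove that
\begin{equation}\label{e:upper}
  \mu(\cF\stm\cK_1)\le\tfrac12\,\eps p^k.
\end{equation}
Together with \eqref{e:lower}, this gives $\eps=0$ and then $\cF=\cK_1$.

Call $tB\stm B$ the \emph{petal} of $t$; its size is $\Delta(t)$. Say that
$t$ is \emph{regular} if $L:=\Delta(t)$ is crowded and $tD_L\cap D_L=\est$.
For each $L\ge1$, the number of non-regular elements with $\Delta(t)=L$ is at
most $\max\{24L,4L^2\}\le24L^2$. For regular $t$, it follows from
\eqref{e:shape} that
\begin{equation}\label{e:petal}
  tB\stm B=tB_L^+\cup B_L^-,\qquad |B_L^+|+|B_L^-|=L.
\end{equation}
Let $\Lambda$ be the set of those values $L$, taken by $\Delta$ at regular
elements, for which $|B_L^+|\ge3L/4$.

Fix a proper subset $u$ of $B$ with $\cF_u\ne\est$, and put
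  $$ \Lambda_u:=\{L\in\Lambda\colon B\cap K_L\seq u\}. $$
Say that $t$ is \emph{available} if $tB\cap B\seq u$; this implies
$\Delta(t)\ge\delta$. The families $\cF_u$ and $\cF_B$ are cross-intersecting
with respect to the petals of the available elements. We call an available
element \emph{major} if it is regular and $\Delta(t)\in\Lambda_u$, and
\emph{minor} otherwise.

Let $\Omega$ be the family of all subsets of $G\stm B$ containing no petal of
a minor element. To bound the measure of its complement, consider the minor
elements with $\Delta(t)=L$. The non-regular ones contribute at most
$24L^2p^L$. If there are regular ones and $L\notin\Lambda$, then by
\eqref{e:petal} all their petals contain $B_L^-$, which has more than $L/4$
elements; so together they contribute at most $p^{L/4}$. Finally, if
$L\in\Lambda\stm\Lambda_u$, take $v\in(B\cap K_L)\stm u$. An available $t$
has $v\notin tB$, whence $v\in tB_L^-$ by \eqref{e:shape}. There are at most
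$L$ such elements, and they contribute at most $Lp^L$. Altogether,
  $$ 1-\mu(\Omega)\le\sum_{L\ge\delta}\big(25L^2p^L+p^{L/4}\big)\le\frac12. $$

Let $\cD$ be the family of those $z'\seq G\stm B$ for which there is
$z\in\cF_u$ such that $z\cap z'$ contains no petal of a major element. Both
$\cD$ and $\Omega$ are closed under taking subsets, and $\cD\cap\Omega$ is
disjoint from $\cF_B$. By Lemma~\ref{l:harris} we have
$\mu(\cD)\mu(\Omega)\le\eps$, and so
  $$ \mu(\cD)\le2\eps\le\frac12. $$
In particular, major elements exist, and we can define $M:=\min\Lambda_u$.

By \eqref{e:petal}, the family $\cF_u$ and the complement of $\cD$ are
cross-intersecting with respect to the sets $tB_L^+$, where $t$ is major and
$L=\Delta(t)$. For each $L$, these sets have size at least $3L/4$, and no
element lies in more than $L$ of them. Hence Lemma~\ref{l:cross} applies with
  $$ d:=\sum_{L\ge M}Lp^{3L/4}\ll Mp^{3M/4}, $$
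and \eqref{e:cross} yields
  $$ \mu(\cF_u)\le\frac{4d^2\mu(\cD)}{1-\mu(\cD)}\ll\eps M^2p^{3M/2}. $$

All sets $u$ with a given value of $M$ contain $B\cap K_M$, which has at
least $k-M$ elements by \eqref{e:petal}. As subsets of $B$, they therefore
have total measure at most $p^{k-M}$. Summing over $u$ we obtain
  $$ \mu(\cF\stm\cK_1)\ll\eps p^k\sum_{M\ge\delta}M^2p^{M/2}. $$
For $p^\delta$ small enough this implies \eqref{e:upper}, and
Theorem~\ref{t:main} follows.

\section{An application: words agreeing on a translate}\label{s:words}

Two words $x,y\in\{1,\dotsc,q\}^G$ \emph{agree on a translate of $B$} if
their restrictions to some set $tB$ coincide. It was observed in \cite{cfgs}
that for $q=2$, bounding the sets of words which pairwise agree on a
translate is equivalent to bounding the $B$-intersecting families. For
$q\ge|B|+1$, the bound $q^{|G|-|B|}$ follows from the results of Ahlswede and
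Khachatrian~\cite{ak} and Frankl and Tokushige~\cite{ft} on words agreeing in
at least $|B|$ positions. Theorem~\ref{t:main} replaces this threshold with
an absolute constant.

\begin{theorem}\label{t:words}
Let $C$ be the constant of Theorem~\ref{t:main}, let $B$ be a non-empty,
proper subset of a finite group $G$, and let $q\ge2$. If any two words of a
set $W\seq\{1,\dotsc,q\}^G$ agree on a translate of $B$, then
$|W|\le Cq^{|G|-|B|}$. If $q^{\delta(B)}\ge C$, and in particular if
$q\ge C$, then
  $$ |W|\le q^{|G|-|B|}. $$
\end{theorem}

\begin{proof}
We use the standard compression. Given a position $v$ and a letter $c\ne1$,
replace each word $x\in W$ having $x_v=c$ with the word $x'$ obtained by
changing this letter to $1$, unless $x'$ is already in $W$. The size of $W$
is unchanged. The only pairs which lose a position of agreement are those
where $x$ is replaced, while a word $y$ with $y_v=c$ is kept. In this case
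$y'\in W$, so that $x$ and $y'$ agree on a translate. This translate avoids
$v$, and hence $x'$ and $y$ agree on it too.

Repeating the operation, we can assume that $W$ is closed under changing
letters to $1$. Given $x,y\in W$, change to $1$ all letters of $x$ in the
positions where it agrees with $y$. The resulting word of $W$ agrees with $y$
only in those positions $v$ where $x_v=y_v=1$. Therefore the sets
$\{v\colon x_v=1\}$, $x\in W$, form a $B$-intersecting family $\cF$. Since
$|W|\le q^{|G|}\mu_{1/q}(\cF)$, it remains to apply Theorem~\ref{t:main} with
$p=1/q$.
\end{proof}

The last bound is attained by prescribing the letters on $B$. What remains of
the conjecture of \cite{cfgs} is to decide whether, for cyclic groups and
$q=2$, the assumption $q^{\delta(B)}\ge C$ can be removed.

\begin{thebibliography}{99}

\bibitem{ak} R.~Ahlswede and L.~H.~Khachatrian, The diametric theorem in
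Hamming spaces---optimal anticodes, \emph{Adv. in Appl. Math.} \textbf{20}
(1998), 429--449.

\bibitem{cfgs} F.~R.~K.~Chung, P.~Frankl, R.~L.~Graham, and J.~B.~Shearer,
Some intersection theorems for ordered sets and graphs, \emph{J. Combin.
Theory Ser.~A} \textbf{43} (1986), 23--37.

\bibitem{dgms} M.~DeVos, L.~Goddyn, B.~Mohar, and R.~\v S\'amal, A quadratic
lower bound for subset sums, \emph{Acta Arith.} \textbf{129} (2007),
187--195.

\bibitem{e} D.~Ellis, Intersection problems in extremal combinatorics:
theorems, techniques and questions old and new, arXiv:2107.06371.

\bibitem{eff} D.~Ellis, Y.~Filmus, and E.~Friedgut, Triangle-intersecting
families of graphs, \emph{J. Eur. Math. Soc.} \textbf{14} (2012), 841--885.

\bibitem{eh} P.~Erd\H os and H.~Heilbronn, On the addition of residue classes
mod~$p$, \emph{Acta Arith.} \textbf{9} (1964), 149--159.

\bibitem{ft} P.~Frankl and N.~Tokushige, The Erd\H os--Ko--Rado theorem for
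integer sequences, \emph{Combinatorica} \textbf{19} (1999), 55--63.

\bibitem{f} E.~Friedgut, On the measure of intersecting families, uniqueness
and stability, \emph{Combinatorica} \textbf{28} (2008), 503--528.

\bibitem{fghk} Z.~F\"uredi, J.~R.~Griggs, R.~Holzman, and D.~J.~Kleitman,
Representations of families of triples over $GF(2)$, \emph{J. Combin. Theory
Ser.~A} \textbf{53} (1990), 306--315.

\bibitem{gw} J.~R.~Griggs and J.~W.~Walker, Anticlusters and intersecting
families of subsets, \emph{J. Combin. Theory Ser.~A} \textbf{51} (1989),
90--103.

\bibitem{h} T.~E.~Harris, A lower bound for the critical probability in a
certain percolation process, \emph{Proc. Cambridge Philos. Soc.} \textbf{56}
(1960), 13--20.

\bibitem{imr} R.~Impagliazzo, C.~Moore, and A.~Russell, An entropic proof of
Chang's inequality, \emph{SIAM J. Discrete Math.} \textbf{28} (2014),
173--176.

\bibitem{kl} N.~Keller and N.~Lifshitz, The junta method for hypergraphs and
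the Erd\H os--Chv\'atal simplex conjecture, \emph{Adv. Math.} \textbf{392}
(2021), 107991.

\bibitem{kz} A.~Kupavskii and D.~Zakharov, Spread approximations for
forbidden intersections problems, \emph{Adv. Math.} \textbf{445} (2024),
109653.

\bibitem{l} V.~F.~Lev, Translation invariance in groups of prime order,
arXiv preprint, 2009.

\bibitem{o} J.~E.~Olson, An addition theorem modulo $p$, \emph{J. Combin.
Theory} \textbf{5} (1968), 45--52.

\bibitem{r} P.~A.~Russell, Families intersecting on an interval,
arXiv:0710.1797.

\end{thebibliography}

\end{document}
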